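# Chen's theorem with a prescribed number of large prime factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen's theorem does not decide whether the second summand has one prime factor or two. We show that the number of prime factors can be prescribed once very small primes are disregarded. For each $k\ge2$, every large even integer $N$ is the sum of a prime and an integer having exactly $k$ prime factors larger than $(\log\log N)^{2+\varepsilon}+\omega(N)^{1+\varepsilon}$. Analogous results are proved for $p+2$.

2020 *Mathematics Subject Classification*: 11P32, 11N36, 11N05.

**Contents**

§ 1. Introduction
§ 2. Preliminary lemmas
§ 3. A random determinant matrix
§ 4. Minor arcs
§ 5. Major arcs
§ 6. The bilinear estimate
§ 7. Proof of Theorem 4
§ 8. Proofs of Theorems 1, 2 and 3
References

## § 1. Introduction

Write $\omega(n)$ for the number of distinct prime factors of $n$, and $\Omega_y(n)$ for the number of its prime factors exceeding $y$, counted with multiplicity. The letters $p$ and $\ell$ are reserved for primes. For even $N$ put
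$$E_k(N;y):=|\{p<N:\Omega_y(N-p)=k\}|,\qquad C_N:=\prod_{p\mid N,\,p>2}\frac{p-1}{p-2}\prod_{p>2}\Big(1-\frac1{(p-1)^2}\Big).$$
Goldbach's conjecture says that $E_1(N;1)>0$ for $N\ge4$. Chen [2] proved, for large $N$, that
$$E_1(N;1)+E_2(N;1)\ge \lambda\,\frac{C_NN}{(\log N)^2}\tag{1.1}$$
with $\lambda=0.67$. After a series of improvements described in [20], Wu obtained $0.836$ in [20] and $0.899$ in [21], and R. Li [11] reached $1.9728$. In another direction, J. Li & J. Liu [10] and Guo et al. [4] restricted the size of the smaller prime factor of $N-p$.

None of these results says which of the two terms in (1.1) is positive. The obstacle is the parity phenomenon: the integers with an even number of prime factors and those with an odd number look alike to a sieve (see [5]). The same obstacle arises for $\Omega_y$ when $y$ is small.

In 2026, OpenAI [14], [15] introduced bilinear estimates for shifted primes which overcome this obstacle, and proved that $\mu(p-1)=1$ infinitely often. The method was developed by Lü, Wang & Wu, by Hu, Lü, Wang & Wu [7] and by Hughes [8], who gives an account of these works. In particular, [8] counts the solutions of $p+h=aq$, with $q$ prime and $a$ a product of a large fixed number of primes. There the shift $h$ is fixed, and every prime factor of $a$ exceeds a power of $\log p$.

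We treat Goldbach's equation, and we reduce the number of large prime factors to two.

**Theorem 1.** *Let $0<\varepsilon\le1$ and $k\ge2$. There is a constant $C=C(\varepsilon,k)$ such that, for every sufficiently large even $N$,*
$$E_k(N;y)\ge \frac N{(\log N)^C},\qquad y=(\log\log N)^{2+\varepsilon}+\omega(N)^{1+\varepsilon}.$$

For $k=2$, this says that $N-p$ can be a product of exactly two large primes and a $y$-smooth number. The term $\omega(N)^{1+\varepsilon}$ is present because the prime factors of $N$ are not available as factors of $N-p$.

In the twin prime problem this term disappears.

**Theorem 2.** *Let $0<\varepsilon\le1$ and $k\ge2$, and let $h\ne0$ be even. For sufficiently large $x$ and $y=(\log\log x)^{2+\varepsilon}$, we have*
$$|\{p\le x:\Omega_y(p+h)=k\}|\ge x/(\log x)^{C(\varepsilon,k)}.$$

Instead of the smallest primes, we may disregard a thin set of primes chosen in advance.

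**Theorem 3.** *Let $h\neq0$ be even. Let $\mathcal R^*$ be a set of primes having at least $t^{1/2+\varepsilon}$ elements up to $t$, for arbitrarily large $t$. Then there are infinitely many primes $p$ such that $p+h=ap_1p_2$, where $a$ is a product of $O_\varepsilon(1)$ primes from $\mathcal R^*$.*

The sum of the reciprocals of such a set $\mathcal R^*$ can be as small as we please.

These three theorems follow from one asymptotic formula. Let $X$ be large, and put
$$L:=\log X,\qquad Y:=\exp(L^{1/4}).$$
Let $c$ be an even integer with $c=4X$ or $0<|c|\le X/2$. Let $\mathcal P$ be the set of primes in $(Y,2Y]$ not dividing $c$. Fix a smooth function $W\ge0$, supported in $[1,2]$, with $\int W=1$, and define
$$r(u):=\sum_{|c-p|=up'}W(p/X)\log p\,\log p'.$$
Finally, let $\mathcal R$ be a set of $R$ primes in $(y,2y]$, none dividing $c$, such that
$$R\min(R,L^{1/5})\ge y^{1+\varepsilon}(\log L)^2.\tag{1.2}$$

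**Theorem 4.** *For $\varepsilon,\sigma>0$ there is $C=C(\varepsilon,\sigma)$ with the following property. If $X$ is sufficiently large and (1.2) holds, there is a non-empty set $\mathcal A\subset[1,L^C]$, consisting of products of at most $C\log L/\log y$ distinct primes of $\mathcal R$, such that*
$$\sum_{a\in\mathcal A}\sum_{\ell\in\mathcal P}r(ae\ell)=\{1+O(L^{-\sigma})\}\,X\sum_{a\in\mathcal A}\sum_{\ell\in\mathcal P}\frac{2C_{ae\ell|c|}}{ae\ell}$$
*for every positive integer $e\le L^\sigma$ coprime to $c$.*

The proof starts as in the works quoted above (see [7, § 4.1]). Cauchy's inequality leads to a determinant equation, and multiplying by auxiliary primes turns its solutions into the edges of a graph of large degree. The use of divisibility graphs against the parity phenomenon goes back in this form to Helfgott & Radziwiłł [6]. The gain in degree is the one familiar from the resonance method [19]. On the major arcs we exploit a short prime factor, following Matomäki & Radziwiłł [12].

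The new point is to separate two roles played by the auxiliary primes. The primes of $\mathcal R$ serve only to raise the degree. We need no information on the divisibility conditions they impose, so they can be very small or very sparse. All the randomness comes from the single prime $\ell$. The graph then becomes a random submatrix of a dense matrix, which we bound by a matrix moment inequality in the manner of Rudelson & Vershynin [17]. This argument is uniform in $c$.

**Remark 1.** (i) We do not reach $k=1$, nor $y=1$. Goldbach's conjecture, the twin prime conjecture and the positivity of $E_2(N;1)$ are not proved here.

(ii) All four theorems use the zero-free half-plane of the recent preprint [16], stated as Lemma 2.1. No result of [7], [8], [14] or [15] is assumed.

## § 2. Preliminary lemmas

We keep the notation $X,L,Y,c,\mathcal P$, and put
$$Z:=\exp(L^{1/2}),\qquad Q:=Y^{1/100},\qquad B:=Y^{1/1000}.$$
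Let $\mathcal S$ be the set of positive integers with no prime factor $\le Z$. We write $m\sim M$ for $M<m\le2M$, $x\wedge x'$ for the determinant of two plane vectors, and $\|\cdot\|$ for the operator norm. The function $e(t)$ is $\exp(2\pi it)$, and $d_2$ is the divisor function.

**Lemma 2.1** ([16]). *No Dirichlet $L$-function, including $\zeta(s)$, has a zero with $\operatorname{Re}s>7/8$.*

**Lemma 2.2.** *Let $\chi$ be a character of modulus at most $X^2$, let $|\tau|\le X^2$, and let $X^{1/10}\le M\le X$. Then*
$$\sum_{\ell\sim Y}\chi(\ell)\ell^{i\tau}\ll Y^{7/8}L^2+\mathbf 1_{\chi\ \mathrm{principal}}\frac Y{1+|\tau|},\tag{2.1}$$
$$\sum_{m\sim M,\ m\in\mathcal S}\mu(m)\chi(m)m^{i\tau}\ll M\exp(-L^{1/3}).\tag{2.2}$$

*Proof.* The first bound follows from Lemma 2.1 and the explicit formula.

By Lemma 2.1 and Littlewood's three circles argument, $1/L(s,\chi)\ll\exp(O(L^{1/10}))$ for $\operatorname{Re}s\ge0.99$ and $|\operatorname{Im}s|\le2X^2$. For $\operatorname{Re}s\ge1-L^{-1/2}$, the Euler factors at the primes $p\le Z$ contribute $L^{O(1)}$. Now apply Perron's formula at height $Z$ and move the contour to $\operatorname{Re}s=1-L^{-1/2}$. This gives (2.2). □

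The next three lemmas are classical; see [13, Theorem 6.4], [9, Chapter 13] and [1], respectively.

**Lemma 2.3.** *For $q,T\ge1$,*
$$\sum_{\chi\bmod q}\int_{-T}^T\Big|\sum_{n\le N}a_n\chi(n)n^{i\tau}\Big|^2d\tau\ll(qT+N)\sum_{n\le N}|a_n|^2.$$

**Lemma 2.4.** *Let $(j,q)=1$, $|\theta-j/q|\le q^{-2}$ and $V_1,V_2\ge1$. Then*
$$\big\|(e(\theta uv))_{|u|\le V_1,\,|v|\le V_2}\big\|^2\ll(V_1V_2/q+V_1+V_2+q)\log(2qV_1V_2).$$

**Lemma 2.5.** *Let $\lambda_1\le\lambda_2$ be the successive minima of a symmetric convex body $\Omega\subset\mathbb R^2$ with respect to a lattice $\Gamma$. Then $\lambda_1\lambda_2\asymp\det\Gamma/\operatorname{area}\Omega$. In a suitable basis of $\Gamma$, the points of $\Gamma\cap\Omega$ have coordinates $O(1/\lambda_1)$ and $O(1/\lambda_2)$. Every coset of $\Gamma$ has $O(1+1/\lambda_1+\operatorname{area}\Omega/\det\Gamma)$ points in $\Omega$.*

For a random variable $\xi$, write $[\xi]_k:=(\mathbb E|\xi|^k)^{1/k}$.

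**Lemma 2.6** ([3, Theorem A.1]). *Let $H_i$ be independent random positive semidefinite matrices of size $n\ge3$, and let $k\ge2\log n$. Then*
$$\Big[\Big\|\sum_iH_i\Big\|\Big]_k\ll\Big\|\sum_i\mathbb EH_i\Big\|+k\Big[\max_i\|H_i\|\Big]_k.$$

We call a pair $P=(P_1,P_2)$ of positive integers a *root* if $(P_1,cP_2)=1$. For a root $P$, there is a unique $z\in\mathbb Z^2$ with $P\wedge z=c$ and $0\le z_1<P_1$. It satisfies $(P_1,z_1)=1$. We put
$$\rho(P):=z_1/P_1,\qquad \mathfrak l_p(P):=\{(u,v)\in\mathbb F_p^2:uP_1+vz_1=0\}.$$
Thus $\mathfrak l_p(P)$ is one of the $p+1$ lines through the origin of $\mathbb F_p^2$.

**Lemma 2.7.** *Let $X^{1/10}\le U\le X^{3/5}$ and $X^{1/2}/2\le V\le X$. Let $d\le X^{1/1000}$ be squarefree and coprime to $c$, and let $I\subset[0,1)$ be an interval. The number of roots with $P_1\sim U$, $P_2\sim V$, $\rho(P)\in I$ and prescribed lines $\mathfrak l_p(P)$ for $p\mid d$ is*
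$$\mathcal N\,|I|\prod_{p\mid d}\frac1{p+1}+O(UVX^{-1/20}),$$
*where $\mathcal N\ll UV$ is the number of all roots with $P_1\sim U$ and $P_2\sim V$.*

*Proof.* Each choice of lines corresponds to $\varphi(d)$ primitive classes of $(P_1,z_1)$ modulo $d$. Fix one of these classes.

Given $P_1$ and $z_1$, we have to count the $P_2\sim V$ with $P_2\equiv-c\bar z_1\pmod{P_1}$. Detect the class of $z_1$ modulo $d$ by additive characters and complete the sum. Weil's bound gives
$$\sum_{z_1}e(hc\bar z_1/P_1)\ll(h,P_1)^{1/2}P_1^{1/2+o(1)}.$$
By the Erdős–Turán inequality, we may therefore replace the number of $P_2$ by $V/P_1$, with a total error $O(U^{3/2+o(1)})$.

Next we remove the conditions $(P_1,z_1)=1$ and $(P_1,c)=1$ by Möbius inversion. As the class is primitive and $(c,d)=1$, we obtain
$$\frac{UV|I|}{d^2}\sum_{(g,d)=1}\ \sum_{f\mid c}\frac{\mu(g)\mu(f)}{g[g,f]}+O(VX^{o(1)}).$$
The main term does not depend on the class. Summing over all the classes, with $I=[0,1)$, identifies it. □

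## § 3. A random determinant matrix

Let $1\le A\le B$, and let $\mathcal D$ be a non-empty set of squarefree integers $\le B$ coprime to $c$. For $D,D'\in\mathcal D$ we always write
$$E:=(D,D'),\qquad b:=D/E,\qquad a:=D'/E.$$
Let $|\xi(D,D')|\le1$, with $\xi(D,D')=0$ unless $a,b\sim A$. We suppose that each row and each column of $\xi$ has at most $\Delta A$ non-zero entries.

Fix a smooth $w\ge0$, supported in $[-1,1]$, with $\int w=1$. Put $H:=AY/Q^2$, and define for $u\in\mathbb Z$
$$\kappa_0(u):=\frac1Hw\Big(\frac uH\Big)\sum_{q\le Q}\ \sum_{\substack{j\bmod q\\(j,q)=1}}e\Big(\frac{ju}q\Big),\qquad\kappa_1(u):=\mathbf 1_{u=0}-\kappa_0(u).$$
Both functions vanish for $|u|>H$, and
$$\kappa_0(u)\ll Q^4/(AY),\qquad\sum_u|\kappa_1(u)|\ll Q^2.\tag{3.1}$$
Put $\hat\kappa_1(\theta):=\sum_u\kappa_1(u)e(-\theta u)$. The fractions $j/q$ are $Q^{-2}$-separated. Hence Poisson summation gives $\hat\kappa_1\ll1$, and
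$$\hat\kappa_1(\theta)\ll1/Q\qquad\text{if }q\le Q\text{ and }|\theta-j/q|\le Q/(AY).\tag{3.2}$$

Let $C_1$ be a large absolute constant. For $Y\le V_0\le4BY$ and real $\rho_0$, put
$$\Omega(V_0,\rho_0):=\{(u,v)\in\mathbb R^2:|v|\le C_1V_0,\ |u+v\rho_0|\le C_1\}.$$
We call $\Omega=\Omega(V_0,\rho_0)$ *regular* if $Y^{-2/3}\Omega$ contains no non-zero integer point.

Fix a partition $\mathcal P=\mathcal P_1\cup\mathcal P_2$. Given lines $\mathfrak l_p\subset\mathbb F_p^2$ and a squarefree $d$, let $\Gamma_d$ be the lattice of those $x\in\mathbb Z^2$ which lie on $\mathfrak l_p$ for every $p\mid d$. It has index $d$.

We define a matrix $T$ as follows. Its rows are the triples $(D,\ell,x)$ with
$$D\in\mathcal D,\qquad V_0/C_1\le DY\le C_1V_0,\qquad\ell\in\mathcal P_1,\qquad0\ne x\in\Gamma_{D\ell}\cap\Omega.$$
Its columns $(D',\ell',x')$ are defined in the same way with $\mathcal P_2$. Its entries are
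$$\xi(D,D')\,\kappa_1\Big(\frac{x\wedge x'}E-b\ell+a\ell'\Big).\tag{3.3}$$
The argument of $\kappa_1$ is an integer because $x,x'\in\Gamma_E$.

**Proposition 1.** *Let $\Omega$ be regular, and put $k_0:=\lceil10L^{1/4}\rceil$. If the lines $\mathfrak l_p$ are independent and uniformly distributed, then*
$$\big[\|T\|\big]_{2k_0}\ll k_0(1+\sqrt\Delta).$$

*Proof.* We fix the lines $\mathfrak l_p$ for $p\le B$ arbitrarily. Let $\mathcal M$ be the matrix defined like $T$, but with $\Gamma_D,\Gamma_{D'}$ in place of $\Gamma_{D\ell},\Gamma_{D'\ell'}$. By Lemma 2.5, it has $O(B^2Y^2)$ rows and columns.

By regularity, $2\Omega$ contains no non-zero point of $\ell\mathbb Z^2$. So each $x$ lies on exactly one line modulo $\ell$. The rows of $\mathcal M$ thus fall into blocks $\beta$, each given by a prime $\ell$ and a line modulo $\ell$. The columns fall into similar blocks $\beta'$. We obtain $T$ by keeping one random block for each prime.

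With the obvious notation for submatrices, we shall prove
$$\|\mathcal M\|\ll Y,\qquad\|\mathcal M_{\beta\bullet}\|^2+\|\mathcal M_{\bullet\beta'}\|^2\ll Y(1+\Delta),\qquad\|\mathcal M_{\beta\beta'}\|\ll1.\tag{3.4}$$

*1° The whole matrix.* Fix $D,D'$ with $\xi(D,D')\ne0$, and write $\kappa_1(u)=\int_0^1\hat\kappa_1(\theta)e(\theta u)\,d\theta$. By Parseval's identity in the variables $\ell$ and $\ell'$, the corresponding submatrix has norm at most
$$\sup_\theta|\hat\kappa_1(\theta)|\,\|U_\theta\|,\qquad U_\theta:=\big(e(\theta\,x\wedge x'/E)\big)_{x,x'\in\Gamma_E\cap\Omega}.$$
By Lemma 2.5, in a suitable basis of $\Gamma_E$ the coordinates are bounded by numbers $V_1,V_2$ with
$$V_1V_2\asymp V_0/E\asymp AY,\qquad V_2\le V_1\ll Y^{2/3}.$$
In this basis $x\wedge x'/E=\pm(u_1u_2'-u_2u_1')$. Hence $U_\theta$ is a submatrix of a tensor product of two matrices of the kind in Lemma 2.4.

Choose a reduced fraction $j/q$ with $q\le AY/Q$ and $|\theta-j/q|\le Q/(qAY)$. If $q>Q$, Lemma 2.4 gives $\|U_\theta\|\ll AYL/Q$. If $q\le Q$, we use (3.2) and the trivial bound $\|U_\theta\|\ll AY$. In both cases the submatrix has norm $O(AYL/Q)$. There are at most $B$ values of $D$ and of $D'$, so $\|\mathcal M\|\ll B^2YL/Q\ll Y$.

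*2° The blocks.* By Lemma 2.5, a block has $O(BY^{2/3})$ elements. By (3.1), the contribution of $\kappa_0$ to $\mathcal M_{\beta\bullet}$ has squared Hilbert–Schmidt norm $\ll B^3Q^8Y^{2/3}\le Y$. Its contribution to $\mathcal M_{\beta\beta'}$ has Hilbert–Schmidt norm $\ll BQ^4Y^{-1/3}\le1$.

What remains of (3.3) is supported on the solutions of
$$x\wedge x'=D\ell-D'\ell'.\tag{3.5}$$

*A given column satisfies (3.5) with at most one row of a given block.* Indeed, (3.5) gives $x\wedge x'\equiv-D'\ell'\not\equiv0\pmod\ell$. On a given line, this determines $x$ modulo $\ell$. By regularity it determines $x$, and then (3.5) determines $D$. The same holds with rows and columns exchanged, and the last bound in (3.4) follows.

*A given row satisfies (3.5) with $O(\Delta Y)$ columns for which $\xi(D,D')\neq0$.* Fix $D'$. Then $x'$ determines $\ell'$, and $x\wedge x'\equiv D\ell\pmod a$. Since $(D\ell,a)=1$, this congruence is either insoluble in $\Gamma_{D'}$ or defines a coset of a sublattice of index $a$ in $\Gamma_{D'}$. By Lemma 2.5, it has
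$$\ll Y^{2/3}+V_0/(D'a)\ll Y/A$$
solutions in $\Omega$. There are at most $\Delta A$ values of $D'$, which proves the assertion.

The squared norm of a matrix is at most its largest absolute row sum times its largest absolute column sum. Hence $\|\mathcal M_{\beta\bullet}\|^2\ll Y(1+\Delta)$. The bound for $\mathcal M_{\bullet\beta'}$ is symmetric.

*3° Sampling.* Let $\Pi,\Pi'$ be the projections onto the retained rows and columns, so that $T=\Pi\mathcal M\Pi'$. They are independent.

Let $\mathcal K$ be a fixed matrix with the same rows as $\mathcal M$ and no more columns. The matrix $\mathcal K^*\Pi\mathcal K$ is a sum over $\ell$ of independent positive semidefinite matrices, and its expectation is at most $Y^{-1}\mathcal K^*\mathcal K$. So Lemma 2.6 gives
$$\big[\|\Pi\mathcal K\|^2\big]_{k_0}\ll Y^{-1}\|\mathcal K\|^2+k_0\max_\beta\|\mathcal K_{\beta\bullet}\|^2.\tag{3.6}$$
Apply the same inequality to the columns, conditionally on $\Pi$. There are $O(Y^2)$ blocks $\beta'$, and $Y^{2/k_0}\ll1$. Therefore
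$$\big[\|T\|^2\big]_{k_0}\ll Y^{-1}\big[\|\Pi\mathcal M\|^2\big]_{k_0}+k_0\max_{\beta'}\big[\|\Pi\mathcal M_{\bullet\beta'}\|^2\big]_{k_0}.$$
Applying (3.6) to both terms, and then (3.4), we obtain $[\|T\|^2]_{k_0}\ll k_0^2(1+\Delta)$. □

## § 4. Minor arcs

Let
$$M,M'\ge X^{1/10},\qquad X/4\le MM'\le2X.\tag{4.1}$$
Let $\alpha_1,\dots,\alpha_4$ be sequences bounded by $1$ and supported on the elements of $\mathcal S$ coprime to $c$. For coprime $a,b\sim A$, both coprime to $c$, and for $i=0,1$, define
$$\Sigma_i(b,a):=\sum_{\substack{\ell,\ell'\in\mathcal P\\\ell\ne\ell'}}\ \sum_{\substack{m,r\sim M,\ n,s\sim M'\\ c\,\mid\, b\ell mn-a\ell'rs}}\alpha_1(m)\alpha_2(n)\alpha_3(r)\alpha_4(s)\,\kappa_i(t-b\ell+a\ell'),$$
where $t:=(b\ell mn-a\ell'rs)/c$. Every non-zero term has $|t|\le4AY$.

**Proposition 2.** *With $\mathcal D,\xi,\Delta$ as in § 3, we have*
$$\sum_{D,D'\in\mathcal D}\xi(D,D')\,\Sigma_1(b,a)\ll|\mathcal D|\,XYL^{1/4}(1+\sqrt\Delta).$$

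*Proof.* By symmetry we may suppose that $M\le M'$. A sum over $\ell\ne\ell'$ is four times the average, over all partitions $\mathcal P=\mathcal P_1\cup\mathcal P_2$, of the sum over $\mathcal P_1\times\mathcal P_2$. So we may restrict to $\ell\in\mathcal P_1$ and $\ell'\in\mathcal P_2$.

The sum is then a bilinear form, with rows $(D,\ell,m,s)$ and columns $(D',\ell',r,n)$. To these we attach the vectors
$$P=(D\ell m,s),\qquad P'=(D'\ell'r,n),\qquad\text{so that}\quad P\wedge P'=Ect.$$
In a non-zero term we have $t\ne0$, since $\ell\nmid a\ell'rs$. The integers $(m,s)$ and $(r,n)$ belong to $\mathcal S$ and divide $t$, while $|t|<Z$. Hence both are equal to $1$. We may thus keep only those rows and columns whose vectors are roots.

*1° Cells.* In a non-zero term, $P_1/P_2$ and $P_1'/P_2'$ are congruent modulo $c$. Their logarithms differ by at most $\eta:=16|c|/X\le64$.

A *cell* is given by a reduced class modulo $c$ and an integer $j$. It contains the rows of this class with $\log(P_1/P_2)\in[j\eta,(j+1)\eta)$, and the columns of this class with $\log(P_1'/P_2')\in[(j-1)\eta,(j+2)\eta)$. Each non-zero term belongs to exactly one cell, and each column belongs to three cells.

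Let $P$ be a root with $P_1\sim U$ and $P_2\sim M'$, where $U=2^\nu YM$ and $YM\le U\le4BYM$. Put $V_0:=U/M$ and $I_0:=\lceil V_0\rceil$. Define $i$ by $i\le I_0\rho(P)<i+1$. Let $T(P)$ be the matrix of § 3 formed from $\Omega(V_0,i/I_0)$ and the lines $\mathfrak l_p(P)$. We call $P$ regular if this region is regular.

Suppose that $P$ is the vector of a row. The vectors $P,z$ form a basis of the lattice $\{x\in\mathbb Z^2:c\mid P\wedge x\}$. So every vector $P''$ of the same cell can be written as $uP+vz$. We have
$$P_1''=P_1(u+v\rho(P))\asymp U,\qquad|cv|=|P\wedge P''|\ll\eta UM'\ll|c|V_0.$$
Hence $(u,v)\in\Omega(V_0,i/I_0)$, and the integer $D''\in\mathcal D$ attached to $P''$ satisfies $D''Y\asymp V_0$. Moreover, $p\mid P_1''$ if and only if $(u,v)\in\mathfrak l_p(P)$. Determinants of vectors are $c$ times the determinants of their coordinates. Consequently, *the matrix of the cell is a submatrix of $T(P)$.*

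*2° Irregular rows.* If $\Omega(V_0,i/I_0)$ is not regular, then $vi/I_0$ is within $O(Y^{-2/3})$ of an integer for some $1\le v\ll V_0Y^{-2/3}$. Each $v$ accounts for $O(V_0Y^{-2/3})$ values of $i$. So the proportion of irregular $i$ is $O(BY^{-1/3})$.

Fix $U$, such an $i$, the integers $D,D',\ell,\ell'$, and the coordinates $(u,v)$ of $P'$, which are coprime. The conditions $\ell\mid P_1$ and $\ell'\mid P_1'$ prescribe $\mathfrak l_\ell(P)$ and $\mathfrak l_{\ell'}(P)$. By Lemma 2.7, there are $O(UM'/(I_0Y^2))$ possible $P$. For each $v$ there are $O(1)$ values of $u$, so by (3.1) the sum of $|\kappa_1|$ over $(u,v)$ is $O(Q^2)$. The irregular rows therefore contribute
$$\ll BY^{-1/3}\cdot B^2Y^2\cdot Q^2\cdot BYX/Y^2=B^4Q^2XY^{2/3}\ll XY.$$
We delete these rows.

*3° Regular rows.* Fix $U$ and a regular $i$. Expand $\operatorname{tr}(TT^*)^{k_0}$ over closed walks in the set of all possible triples $(D,\ell,x)$. There are at most $Y^{6k_0}$ terms. Each is $O(4^{k_0})$ times the indicator of a condition on the lines $\mathfrak l_p$, $p\mid d$, where $d\le(2BY)^{2k_0}$.

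All these quantities are $\exp(O(L^{1/2}))$. So Lemma 2.7 gives
$$\sum_P\operatorname{tr}\big(T(P)T(P)^*\big)^{k_0}=\frac{\mathcal N}{I_0}\,\mathbb E\operatorname{tr}(TT^*)^{k_0}+O(UM'X^{-1/30}),$$
where $P$ runs over the roots with the given $U$ and $i$.

Let $\lambda:=C_2k_0(1+\sqrt\Delta)$, with $C_2$ a large absolute constant. By Proposition 1, the expectation is at most $Y^3(\lambda/3)^{2k_0}\le Y^{-17}\lambda^{2k_0}$. Summing over $U$ and $i$, we find that only $O(XY^{-15})$ regular roots have $\|T(P)\|>\lambda$. A cell containing a regular row has $O(Y^6)$ entries, each of size $O(1)$. So the cells containing one of these roots as a row contribute $O(X)$.

The matrix of every other cell has norm at most $\lambda$. There are $O(|\mathcal D|YX)$ rows and columns in all, and their coefficients are bounded by $1$. By Cauchy's inequality, these cells contribute $O(\lambda|\mathcal D|XY)$. □

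## § 5. Major arcs

**Proposition 3.** *In the setting of § 4, suppose that each of $\alpha_1,\alpha_3$ has the form $\mu(m)\mathbf 1_{\mathcal S}(m)\chi_0(m)m^{i\tau_0}$. Here $|\tau_0|\le Y$, and $\chi_0$ is a character whose modulus is a multiple of $c$ and at most $|c|B$. Then*
$$\Sigma_0(b,a)\ll XY^{19/20}.$$

*Proof.* We first restore the terms with $\ell=\ell'$. In these, $t=\ell t_1$ with $t_1=(bmn-ars)/c\ll A$. Given $t_1$, each of $mn$ and $rs$ determines the other. By (3.1), these terms contribute
$$\ll Y\cdot A\cdot\frac{Q^4}{AY}\sum_{n\le8X}d_2(n)^2\ll Q^4XL^3.$$

Now fix one of the at most $Q^2$ fractions $j/q$ occurring in $\kappa_0$. Put $x=\ell mn$, $x'=\ell'rs$ and $T_0:=X/|c|\ge1/4$. Multiply $w((t-b\ell+a\ell')/H)$ by smooth cutoffs to $\ell,\ell'\asymp Y$ and $x,x'\asymp XY$, equal to $1$ on the ranges of summation. Regard the product as a function of
$$\log\ell,\qquad\log\ell',\qquad\log x,\qquad\log(bx/ax').$$
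The last variable is $O(1/T_0)$ on the support. Each derivative in one of the first three variables costs $O(Q^2)$, and each derivative in the last costs $O(T_0Q^2)$. The function is therefore equal to
$$\int_{\mathbb R^4}g(\tau_1,\tau_2,\tau_3,\tau)\,\ell^{i\tau_1}\ell'^{\,i\tau_2}x^{i\tau_3}(bx/ax')^{i\tau}\,d\tau_1d\tau_2d\tau_3d\tau,$$
where, for every fixed $\nu$,
$$g\ll_\nu T_0^{-1}\Big(1+\frac{|\tau|}{T_0Q^2}\Big)^{-\nu}\prod_{i\le3}\Big(1+\frac{|\tau_i|}{Q^2}\Big)^{-\nu}.\tag{5.1}$$

For fixed $\tau_1,\tau_2,\tau_3,\tau$, we have to bound
$$\sum_{c\,\mid\, bx-ax'}e\Big(\frac{j(bx-ax')}{cq}\Big)F(x)F'(x'),\tag{5.2}$$
where
$$F(x):=x^{i(\tau+\tau_3)}\sum_{\ell mn=x}\ell^{i\tau_1}e(-jb\ell/q)\alpha_1(m)\alpha_2(n)$$
and $F'$ is defined similarly.

Both $x$ and $x'$ are coprime to $cq$. The kernel in (5.2) depends only on their classes modulo $cq$, and each class is linked to at most $q$ classes. So (5.2) is at most $q(\mathcal V+\mathcal V')$, where $\mathcal V'$ is the analogue for $F'$ of
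$$\mathcal V:=\frac1{\varphi(|c|q)}\sum_{\chi\bmod|c|q}|\mathcal G(\chi)|^2|\mathcal F(\chi)|^2.$$
Here
$$\mathcal G(\chi):=\sum_{\ell\sim Y}\chi(\ell)e(-jb\ell/q)\ell^{i(\tau+\tau_1+\tau_3)},\qquad\mathcal F(\chi):=\sum_{m,n}\alpha_1(m)\alpha_2(n)\chi(mn)(mn)^{i(\tau+\tau_3)}.$$

Consider the range $|\tau_i|\le Q^3$, $|\tau|\le T_0Q^3$. Expand $e(-jb\ell/q)$ in characters modulo $q$. The absolute values of the coefficients have sum at most $\sqrt q$. By (2.1), we have $\mathcal G(\chi)\ll Q^{1/2}Y^{7/8}L^2$, unless $\chi$ is induced by a character modulo $q$ and $|\tau|\le2Y^{1/8}$.

In that exceptional case, (2.2) gives $\mathcal F(\chi)\ll X\exp(-L^{1/3})$, and the contribution is negligible. In the other case we use Lemma 2.3, together with $\varphi(|c|q)\gg|c|/L$. This yields
$$\int_{|\tau|\le T_0Q^3}\mathcal V\,d\tau\ll\frac L{|c|}\cdot QY^{7/4}L^4\cdot XQ^4\cdot XL^3=T_0XY^{7/4}Q^5L^8.$$
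The same bound holds for $\mathcal V'$.

Outside this range we use $|\mathcal G|\le Y$, Lemma 2.3 on dyadic ranges of $\tau$, and (5.1) with a large $\nu$. The resulting contribution is smaller than that of the range just treated. Collecting the factors, we obtain
$$\Sigma_0(b,a)\ll Q^4XL^3+H^{-1}\cdot Q^2\cdot Q\cdot Q^6\cdot XY^{7/4}Q^5L^8\ll XY^{3/4}Q^{16}L^8.$$
This is sufficient, since $Q=Y^{1/100}$. □

## § 6. The bilinear estimate

Assume (1.2). Since $R\le y$, it implies
$$R\ge y^\varepsilon(\log L)^2,\qquad y^\varepsilon\le L^{1/5}.$$
For a large constant $C_0$, put
$$K:=\lceil C_0\log L/\log y\rceil,\qquad J:=\min(\lfloor R/2\rfloor,\lfloor L^{1/5}\rfloor),\qquad\varrho:=RJ/(K^2y).$$
For large $X$ we then have
$$K\le\log L,\qquad J\ge2K,\qquad K^2/R\le y^{-\varepsilon},\qquad\varrho\ge y^\varepsilon/3.\tag{6.1}$$

The products of $K$ distinct primes of $\mathcal R$ lie in $K$ dyadic intervals. Let $(A_0,2A_0]$ be one containing the most, and let $\mathcal A$ be the set of those which it contains. Then
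$$y^K\le A_0\le(2y)^K\le L^{O(1)},\qquad|\mathcal A|\ge\frac1K\binom RK\ge\frac1K\Big(\frac RK\Big)^K.\tag{6.2}$$

**Proposition 4.** *Let $\sigma>0$, and let $C_0$ be sufficiently large in terms of $\varepsilon$ and $\sigma$. Assume (4.1), and let $|\tau_0|\le Y$. Let $|\beta(n)|\le1$ and $|G(h)|\le1$, with $G(h)=0$ unless $(h,c)=1$. Then*
$$\sum_{a\in\mathcal A}\sum_{\ell\in\mathcal P}\ \sum_{\substack{mn+a\ell h=c,\ h\in\mathbb Z\\m\sim M,\ n\sim M',\ mn\in\mathcal S}}\mu(m)m^{i\tau_0}\beta(n)G(h)\ll\frac{|\mathcal A|X}{A_0L^\sigma}.$$

*Proof.* Only terms with $(mn,c)=1$ occur, so we may impose this condition on $m$ and $n$. Let $f$ be the resulting Dirichlet convolution of the two coefficient sequences. We have $|h|\ll X/(A_0Y)$. By Cauchy's inequality, it suffices to prove
$$\sum_{a,b\in\mathcal A}\ \sum_{\ell,\ell'\in\mathcal P}\ \sum_{h\in\mathbb Z}f(c-a\ell'h)\overline{f(c-b\ell h)}\ll\frac{|\mathcal A|^2XY}{A_0L^{2\sigma}}.\tag{6.3}$$

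We have $|f|\le d_2$. By Shiu's bound [18], the inner sum is $O(XL^4/(A_0Y))$. Hence the terms with $\ell=\ell'$ are negligible.

Put $g_0:=L^{(4\sigma+12)/\varepsilon}$. Two random $K$-subsets of $\mathcal R$ share at least $j$ elements with probability at most $(K^2/R)^j\le y^{-\varepsilon j}$. So at most $K^2|\mathcal A|^2g_0^{-\varepsilon/2}$ pairs have $(a,b)>g_0$. Their contribution to (6.3) is acceptable.

Now fix $g=(a,b)\le g_0$, and rename the two elements of $\mathcal A$ as $ga$ and $gb$. The new integers $a,b$ are coprime, and they satisfy $a,b\sim A:=A_0/g$. Each has $K':=K-\omega(g)$ prime factors, and $K'\ge1$ if $C_0$ is large. For $\ell\ne\ell'$, the equations
$$mn=c-ga\ell'h,\qquad rs=c-gb\ell h$$
have a solution $h$, necessarily unique, if and only if
$$b\ell mn-a\ell'rs=(b\ell-a\ell')c\qquad\text{and}\qquad mn\equiv c\pmod g.$$
We detect the congruence by characters modulo $g$. The sum over $\ell\ne\ell'$ and $h$ then becomes an average, with coefficients of modulus $1$, of sums $\Sigma_0(b,a)+\Sigma_1(b,a)$. The sequences $\alpha_i$ in these sums depend only on the character.

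By Proposition 3, the total contribution of $\Sigma_0$ is $O(|\mathcal A|^2XY^{19/20})$, which is acceptable.

To treat $\Sigma_1$, let $\mathcal D$ be the set of products of $J$ distinct primes of $\mathcal R$. Its elements are at most $(2y)^J\le B$. Put $\xi(D,D')=1$ if $gD/(D,D')$ and $gD'/(D,D')$ both belong to $\mathcal A$, and $\xi(D,D')=0$ otherwise.

Each pair $(b,a)$ arises from exactly $\binom{R-2K'}{J-K'}$ pairs $(D,D')$. Since $2K\le J\le R/2$, we have
$$|\mathcal D|\Big/\binom{R-2K'}{J-K'}\le\Big(\frac{8R}J\Big)^K.$$
Each row or column of $\xi$ has at most $\binom J{K'}\binom R{K'}\le(9JR/K^2)^K$ non-zero entries. By (6.2), we may therefore take $\Delta=g_0(9\varrho)^K$. Proposition 2 now gives
$$\sum_{a,b}\Sigma_1(b,a)\ll XYL\,g_0^{1/2}\big(24\sqrt\varrho\,R/J\big)^K.$$

On the other hand, (6.2) gives $|\mathcal A|^2/A_0\ge K^{-2}(\varrho R/2J)^K$. Summing over $g\le g_0$, we find that the contribution of $\Sigma_1$ to (6.3) is
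$$\ll\frac{|\mathcal A|^2XY}{A_0}\cdot LK^2g_0^{3/2}\Big(\frac{48}{\sqrt\varrho}\Big)^K.$$
By (6.1), $(48/\sqrt\varrho)^K\le y^{-\varepsilon K/3}\le L^{-\varepsilon C_0/3}$. As $g_0$ does not depend on $C_0$, a large choice of $C_0$ proves (6.3). □

## § 7. Proof of Theorem 4

Put $\sigma':=2\sigma+1$. Take $\mathcal A$ as in § 6, with $C_0$ so large that Proposition 4 holds with the exponent $\sigma'+4$. The assertions on the elements of $\mathcal A$ follow from (6.2) and the choice of $K$.

For $u=ae\ell$ and $X\le n\le2X$, put $\vartheta_u(n):=\log p'$ if $|c-n|=up'$ with a prime $p'\nmid c$, and $\vartheta_u(n):=0$ otherwise. Put
$$\delta_u(n):=\vartheta_u(n)-2C_{u|c|}/u.$$
The main term in Theorem 4 is $\gg|\mathcal A|X/(A_0L^{\sigma+1})$, and proper prime powers contribute negligibly. By the prime number theorem, it therefore suffices to prove
$$\sum_{a\in\mathcal A}\sum_{\ell\in\mathcal P}\sum_{n\in\mathcal S}\Lambda(n)W(n/X)\delta_{ae\ell}(n)\ll\frac{|\mathcal A|X}{A_0L^{\sigma'}}.\tag{7.1}$$

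By Vaughan's identity, for $X\le n\le2X$ we have
$$\Lambda(n)=\sum_{d\mid n,\ d\le X^{1/5}}(\lambda_d+\lambda_d'\log n)+\sum_{\substack{mn'=n\\m,n'>X^{1/10}}}\mu(m)\beta(n'),\tag{7.2}$$
where $\lambda_d\ll L$, $\lambda_d'\ll1$ and $0\le\beta(n')\le L$.

*1° The bilinear part.* Split $m$ and $n'$ into $O(L)$ pairs of dyadic ranges satisfying (4.1), and separate the variables in $W(mn'/X)$ by Mellin inversion. The frequencies $|\tau_0|>Y$ are negligible, by the rapid decay of the Mellin transform.

For the term $\vartheta_u$ we apply Proposition 4. Here $G(h)=(\log p')/L$ when $h=\pm ep'$ with $p'\nmid c$ and $|h|\le X$, the sign being that of $c-X$, and $G(h)=0$ otherwise. For the constant term of $\delta_u$ we apply (2.2). Both contributions satisfy (7.1).

*2° The linear part.* Fix $u$, which is at most $Y^2$. Let $\Phi(n)$ denote $W(n/X)$ or $W(n/X)\log n$. It suffices to show, for every fixed $\nu$, that
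$$\sum_{\substack{d\le X^{1/5}\\d\in\mathcal S}}\Big|\sum_{\substack{n\in\mathcal S\\d\mid n}}\Phi(n)\delta_u(n)\Big|\ll_\nu\frac X{uL^\nu}.\tag{7.3}$$

Since $(u,c)=1$, the function $\vartheta_u$ is supported on integers coprime to $cu$. By the Bombieri–Vinogradov theorem and partial summation,
$$\sum_{\substack{q\le X^{2/5}\\(q,cu)=1}}\Big|\sum_{q\mid n}\Phi(n)\vartheta_u(n)-\frac1{u\varphi(q)}\int\Phi\Big|\ll_\nu\frac X{uL^\nu}.$$
We sift by the primes $p\le Z$, using the fundamental lemma [9, Lemma 6.3] at level $X^{1/5}$. For $d\in\mathcal S$ coprime to $c$, the sum with $\vartheta_u$ has the main term
$$\frac{\int\Phi}{u\varphi(d)}\prod_{p\le Z,\ p\nmid cu}\frac{p-2}{p-1}=\{1+O(L/Z)\}\,\frac{2C_{u|c|}}u\cdot\frac{\int\Phi}d\prod_{p\le Z}\Big(1-\frac1p\Big).$$
Apart from the factor in braces, the right-hand side is the main term which the same lemma gives for the constant part of $\delta_u$.

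In both applications the relative error is $O(\exp(-L^{1/2}/5))$. The remainders are summable over $d$ with the required bound, because a modulus determines its $Z$-smooth part. Finally, the $d\in\mathcal S$ with $(d,c)>1$ have reciprocal sum $O(L^2/Z)$, and are negligible. This proves (7.3), and hence (7.1). □

## § 8. Proofs of Theorems 1, 2 and 3

*Proof of Theorem 1.* Take $c=N$ and $X=N/4$. Let $y$ be as in the statement, and put $y_1:=y/2$. Let $\mathcal R$ consist of the primes in $(y_1,y]$ not dividing $N$. Since $\omega(N)\le y^{1/(1+\varepsilon)}$, we have $R\gg y/\log y$. Moreover,
$$(\log L)^2\ll y^{1-\varepsilon/3},\qquad y\ll L^2.$$
Hence (1.2) holds with $y_1$ and $\varepsilon/20$ in place of $y$ and $\varepsilon$.

Let $e$ be a product of $k-2$ primes in $(L^3,2L^3]$ not dividing $N$, and apply Theorem 4 with $\sigma=4k$. We obtain at least $N/L^{O(1)}$ solutions of
$$N-p=ae\ell p'.$$
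Every prime factor of $a$ is at most $y$, while $e\ell p'$ is a product of $k$ primes exceeding $y$. The prime $p$ determines $a$, $\ell$ and $p'$, so the theorem follows. □

*Proof of Theorem 2.* We repeat the preceding argument with $c=-h$, $X=x/2$ and $y=(\log\log x)^{2+\varepsilon}$. In this case $|c-p|=p+h$. □

*Proof of Theorem 3.* By the hypothesis, there are arbitrarily large $y$ for which $\mathcal R:=\mathcal R^*\cap(y,2y]$ has at least $y^{(1+\varepsilon)/2}$ elements. For such a $y>|h|$, take $X=\exp(y^5)$ and $c=-h$. Then
$$R\le y=L^{1/5},\qquad R^2\ge y^{1+\varepsilon},$$
so (1.2) holds with $\varepsilon/2$ in place of $\varepsilon$ when $y$ is large. Theorem 4, with $e=\sigma=1$, gives a prime $p\in[X,2X]$ with $p+h=a\ell p'$, where $a$ is a product of at most $5C$ primes of $\mathcal R$. □
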